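# The subgradient method on tame functions: a descent inequality, convergence of the iterates, and sharp rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a Lipschitz semialgebraic function, any $N$ steps of the subgradient method with step size $\alpha$ satisfy the descent inequality of one proximal step, up to an error $O(\alpha N^\nu)$ for every $\nu>0$. No convexity or regularity is assumed, and the inequality tolerates noise and automatic differentiation. We deduce that bounded runs of the stochastic subgradient method converge almost surely to a single critical point for step sizes $k^{-\gamma}$, $1/2<\gamma\le1$. This fails at $\gamma=1/2$, even without noise. We also determine the almost sure rate of Goldstein stationarity for each $\gamma\in(0,1)$. The best rate is $N^{-1/3+o(1)}$, in every dimension. The results hold in all polynomially bounded o-minimal structures.

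## 1. Introduction

Nonsmooth nonconvex losses in deep learning and topological data analysis are usually minimized by the iteration
$$x_{k+1}=x_k-\alpha_k(v_k+\xi_k),\qquad v_k\in D(x_k).\tag{1}$$
Here $D$ is the Clarke subdifferential $\partial f$ or the output of automatic differentiation, and $\xi_k$ is noise.

Leygonie, Carrière, Lacombe and Oudot [1] observed that only asymptotic guarantees were available for (1) on stratified losses. To obtain a rate, they designed a method that samples a gradient in every nearby stratum. For persistence losses on $n$ vertices there can be $n!$ such strata. We return to the underlying questions: does (1) itself converge, and how fast?

### Previous results

**Limit points.** For definable $f$, the accumulation points of bounded runs are critical, by Davis, Drusvyatskiy, Kakade and Lee [2]. Bolte and Pauwels [3] extended this to automatic differentiation.

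**Convergence of the iterates.** Lai and Song [4] proved convergence of bounded runs in polynomially bounded structures, without noise and for decreasing steps of order $1/k$. Their underlying diameter estimate has exponents that depend on $f$. Chzhen and Schechtman [5] gave another proof. Whitney stratifiability alone does not suffice [6].

**Rates for (1).** Davis and Drusvyatskiy [7] treated weakly convex functions. For general semialgebraic functions, the best rate I know is in [5]. Without noise, the mean square of the Riemannian gradients on nearby strata is $O(N^{-2/(3R+8)})$ after $N$ steps. Here $R+1$ is the number of dimensions occurring in the stratification, and $R$ can equal $n$.

**Other algorithms.** Specially designed randomized methods find a $(\delta,\epsilon)$-Goldstein stationary point of any Lipschitz function with $O(\delta^{-1}\epsilon^{-3})$ queries [8, 9]. This is optimal among dimension-free bounds [10]. On general Lipschitz functions, deterministic methods need $(1/\epsilon)^{\Omega(n)}$ queries [11]; see also [12].

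### What is new

1. We prove a scale-invariant descent inequality for (1) (Theorem 1).
2. The plain method, with or without noise, has complexity $\delta^{-1}\epsilon^{-3-o(1)}$ (Theorem 2).
3. Its bounded runs converge, with or without noise, throughout the range $1/2<\gamma\le1$ (Theorem 3a).
4. The mean square of the Goldstein measure decays as $N^{-2/3+o(1)}$ for $\gamma=2/3$, whatever the function and the dimension (Theorem 3b).
5. The threshold $1/2$ and the mean-square exponent are sharp (Proposition 4).

We measure stationarity as in [1] and [8–12], which differs from the measure in [5]. Our exponents are universal. Our constants are not explicit, and they depend on the dimension and on the function or its complexity.

Lipschitz stratifications were brought into this subject in [4] and [5], which follow the iterates from stratum to stratum. We instead rescale a time window on which the descent inequality fails worst. In the limit, a single point of a single stratum gives a contradiction. This is why the number of strata does not enter the exponents.

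## 2. Statements

Fix a polynomially bounded o-minimal structure on $\mathbb R$, such as the semialgebraic or the globally subanalytic sets. "Definable" refers to this structure. We use standard facts from [19], in particular uniform finiteness, curve selection, and the fact that a definable function tending to $0$ as $r\downarrow0$ is $O(r^\mu)$ for some $\mu>0$.

**Definition.** A pair $(f,D)$ is *$L$-tame* if $f:\mathbb R^n\to\mathbb R$ is definable and $L$-Lipschitz, and there is a finite partition $(M_i)_{i\ge1}$ of $\mathbb R^n$ into definable embedded $C^1$ submanifolds such that
$$\emptyset\ne D(x)\subset\{v\in\partial f(x)+\mathcal N_x:\ |v|\le L\}.$$
Here $\mathcal N_x$ is the normal space at $x$ of the $M_i$ containing $x$. A pair is *locally tame* if on every ball it agrees with an $L$-tame pair for some $L$.

Every locally Lipschitz semialgebraic or subanalytic $f$ gives a locally tame pair $(f,\partial f)$: compose $f$ with the projection onto a larger ball. Definable conservative fields, which model backpropagation, also give locally tame pairs [3, 18].

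Put
$$D_\delta(x)=\overline{\operatorname{conv}}\bigcup_{|y-x|\le\delta}D(y).$$
For $D=\partial f$ this is the Goldstein subdifferential. Call $x$ *$(\delta,\epsilon)$-stationary* if $\operatorname{dist}(0,D_\delta(x))\le\epsilon$, and set
$$\rho(x)=\inf\{r>0:\ x\text{ is }(r,r)\text{-stationary}\}.$$
The function $\rho$ is $1$-Lipschitz. For $D=\partial f$, it vanishes exactly at the Clarke critical points.

For a path $x(\cdot)$ and $s<t$, write
$$e(t)=f(x(t)),\qquad \Phi(s,t)=e(t)-e(s)+\frac{|x(t)-x(s)|^2}{2(t-s)}.$$

**Theorem 1 (descent inequality).** Let $(f,D)$ be $L$-tame and let $0<\nu<1$. There is $C$ with the following property. Let $\alpha>0$, and let $x,w:[0,T]\to\mathbb R^n$ be Lipschitz paths such that $v:=\dot w-\dot x$ satisfies
$$v(t)\in D_{L\alpha}(x(t))\ \text{ a.e.},\qquad |w(t)-w(s)|^2\le L^2\alpha^{1-\nu}|t-s|^{1+\nu}\ \text{ for all }s,t.\tag{2}$$
Then
$$\Phi(s,t)\le CL^2\alpha^{1-\nu}(t-s)^\nu\qquad(0\le s<t\le T).$$
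The constant does not depend on $L$, and it is uniform when $(f,(M_i))$ ranges over a definable family.

In particular, (1) with constant step and no noise satisfies
$$f(x_{k+N})+\frac{|x_{k+N}-x_k|^2}{2\alpha N}\le f(x_k)+C\alpha L^2N^\nu.$$
For semialgebraic $f$ and $D=\partial f$, the constant depends only on $\nu$, $n$, and the number and degrees of the polynomials describing $f$.

In the next two theorems, the steps are positive and deterministic. The noise is a martingale difference sequence such that, for some $\sigma>0$,
$$\mathbb E\exp(|\xi_k|/\sigma)\le3\quad\text{for all }k.\tag{3}$$
This includes zero, bounded and Gaussian noise.

**Theorem 2 (complexity).** Let $(f,D)$ be $L$-tame, with $f(x_1)-\inf f\le\Delta$ and $\sigma\le L$. Let $0<\nu<1/2$ and $\delta,\epsilon>0$. Run (1) for $JN$ steps with constant step $\alpha=\delta/(\epsilon N)$, and pick $k$ uniformly in $\{1,\dots,JN\}$. Then
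$$\mathbb P\big(x_k\text{ is not }(\delta,\epsilon)\text{-stationary}\big)\le\frac{9\Delta}{J\delta\epsilon}+\frac{CL^2}{\epsilon^2N^{1-2\nu}},$$
where $C$ has the same uniformity as in Theorem 1. Hence, for $\epsilon\le L$ and every $\kappa>0$,
$$O\Big(\big(1+\tfrac{\Delta}{\delta\epsilon}\big)\big(\tfrac L\epsilon\big)^{2+\kappa}\Big)$$
steps give success probability at least $9/10$.

**Theorem 3 (convergence and rates).** Let $(f,D)$ be locally tame. Suppose that $\sum\alpha_k=\infty$ and $\alpha_k=O(k^{-\gamma})$, with $0<\gamma\le1$. The following hold almost surely on the event that $(x_k)$ is bounded.

**(a)** If $\gamma>1/2$, then $x_k$ converges to a point $x_*$ with $\rho(x_*)=0$.

**(b)** If $\alpha_k\asymp k^{-\gamma}$ and $\gamma<1$, then for every $\kappa>0$,
$$\frac1N\sum_{N\le k<2N}\rho(x_k)^2=O\big(N^{-\min(\gamma,\,2-2\gamma)+\kappa}\big),\qquad \rho(x_N)^2=O\big(N^{-\min(\gamma,\,1-\gamma)+\kappa}\big).$$
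The implied constants may depend on the run.

**Proposition 4 (sharpness).**

**(a)** There is a locally Lipschitz semialgebraic function on $\mathbb R^4$ with a bounded noiseless run of (1), with steps $\alpha_k=ck^{-1/2}$ for $k\ge k_0$, whose accumulation points form a circle. The function is differentiable at every iterate.

**(b)** For each $\gamma\in(0,1)$, the exponent $\min(\gamma,2-2\gamma)$ cannot be increased, even for polynomials in one variable.

**Persistence losses.** On each of the $n!$ cells of [1], the barcode endpoints are coordinates of the filter function. The diagram distance $W_q$ is a minimum over finitely many matchings. Hence the total persistence and registration losses of [1] are Lipschitz and semialgebraic for rational $q$, and their Fréchet mean loss is locally Lipschitz and semialgebraic. Theorem 2 applies to the first two and Theorem 3 to all three, with no exploration of strata.

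## 3. Lipschitz test fields

### 3.1 The stratification theorem

A stratification of a closed definable set $X$ of dimension $d$ is given by closed definable sets
$$\emptyset=X^{-1}\subset X^0\subset\dots\subset X^d=X,$$
where $X^j\setminus X^{j-1}$ is empty or a $C^1$ manifold of dimension $j$. For $z$ in this manifold, let $P_z$ be the orthogonal projection onto its tangent space. A vector field $V$ is *tangent on* $Y\subset X$ if $P_zV(z)=V(z)$ for all $z\in Y$. The distance to the empty set is $\infty$.

Let $z_0\in X^{j_0}\setminus X^{j_0-1}$. List as $j_1>\dots>j_r$ the indices $i<j_0$ with $\operatorname{dist}(z_0,X^i)<\operatorname{dist}(z_0,X^{i-1})$. Let $z_l$ be a point of $X^{j_l}$ nearest to $z_0$, and put
$$d_l=\operatorname{dist}(z_0,X^{j_l-1}),\qquad Q_0=I,\qquad Q_l=P_{z_1}\cdots P_{z_l}.$$
Thus $d_l=|z_0-z_{l+1}|$ for $l<r$, and $d_r=\infty$.

Our one deep input is the following result of Halupczok and Yin [13, Theorem 1.3.5, with Definitions 1.2.3 and 1.3.3(3)].

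**Uniform Lipschitz stratification.** *Every definable family of closed $d$-dimensional sets admits a definable family of stratifications and a single constant $C$ such that, for all chains as above,*
$$\|(I-P_{z_0})Q_l\|\le C\,d_0/d_l\qquad(1\le l\le r),\tag{4}$$
$$\|(P_{z_0}-P_{z'})Q_l\|\le C\,|z_0-z'|/d_l\qquad(0\le l\le r),\tag{5}$$
*for every $z'\in X^{j_0}$ with $|z'-z_0|<d_0$. The right sides are zero when $d_l=\infty$.*

We always use such stratifications. The next lemma is the extension argument of Mostowski and Parusiński [14, 15]. We include it to record its uniformity and a bound in the supremum norm.

**Lemma 5.** Let $j\ge0$, and let $V$ be a $\Lambda$-Lipschitz field on the ambient space that is tangent on $X^{j-1}$. There is a $C\Lambda$-Lipschitz field $\mathbf V$, tangent on $X$, such that
$$\mathbf V(z)=P_zV(z)\ \text{ on }X^j,\qquad \sup|\mathbf V-V|\le C\sup_{z\in X}|(I-P_z)V(z)|.$$
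The constant $C$ is uniform in the family.

*Proof.* Let $R(z)=(I-P_z)V(z)$ on $X^j$. It vanishes on $X^{j-1}$. For $z_0\in X^j\setminus X^{j-1}$, tangency at $z_1,\dots,z_r$ gives
$$V(z_0)=\sum_{l<r}Q_l\big(V(z_l)-V(z_{l+1})\big)+Q_rV(z_r),\qquad |V(z_l)-V(z_{l+1})|\le2\Lambda d_l.$$
By (4), $|R(z_0)|\le C\Lambda\operatorname{dist}(z_0,X^{j-1})$. By (5), $|R(z_0)-R(z')|\le C\Lambda|z_0-z'|$ for $z'\in X^j$ with $|z_0-z'|<d_0$. If instead $|z_0-z'|\ge d_0$, both points lie within $2|z_0-z'|$ of $X^{j-1}$, and the first bound gives the same conclusion. So $R$ is $C\Lambda$-Lipschitz on $X^j$.

Extend $R$ to the ambient space with the same Lipschitz constant and supremum norm, using Kirszbraun's theorem followed by projection onto a ball. Then $V-R$ is tangent on $X^j$, and the supremum over $X$ of its normal component has at most doubled. Repeat for $j+1,\dots,d$. The later corrections vanish on $X^j$. ∎

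### 3.2 From tangency to subgradients

We need estimates that do not depend on the Lipschitz constant of $f$. We get them by stratifying a graph together with a flattened copy, a device related to bi-Lipschitz contact equivalence [16].

Let $\Omega\subset\mathbb R^d$ be closed, convex and definable, with nonempty interior. Let $G=(G_0,G')$, where $G'=(G_i)_{i\ge1}$, be a Lipschitz definable map on $\Omega$. Put
$$\iota(\zeta)=(\zeta,G_0(\zeta),G'(\zeta)),\qquad \iota^0(\zeta)=(\zeta,0,G'(\zeta)),\qquad X(G)=\iota(\Omega)\cup\iota^0(\Omega).$$
The set $X(G)$ is closed and has dimension $d$. Let $\pi$ be the projection onto the $\zeta$ coordinates.

**Lemma 6.** Let $\mathbf V$ be $\Lambda$-Lipschitz and tangent on $X(G)$, and let $U=\pi\circ\mathbf V\circ\iota$. At every interior point $\zeta$ of $\Omega$, the function $\langle U(\zeta),\cdot\rangle$ is constant on each $\partial G_i(\zeta)$, and
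$$|\langle U(\zeta),\eta\rangle|\le\Lambda|G_0(\zeta)|\qquad\text{for all }\eta\in\partial G_0(\zeta).$$

*Proof.* Let $\mathbf V_i$ be the component of $\mathbf V$ corresponding to $G_i$. For almost every $\zeta$, the map $G$ is differentiable at $\zeta$, and neither $\iota(\zeta)$ nor $\iota^0(\zeta)$ lies in $X^{d-1}$. The tangent spaces at these two points are then the images of $d\iota(\zeta)$ and $d\iota^0(\zeta)$. Hence
$$\mathbf V_i(\iota(\zeta))=\langle U(\zeta),\nabla G_i(\zeta)\rangle,\qquad \mathbf V_0(\iota^0(\zeta))=0.$$
The second identity gives $|\mathbf V_0(\iota(\zeta))|\le\Lambda|G_0(\zeta)|$, which extends to every $\zeta$ by continuity.

The Clarke subdifferential is the convex hull of limits of gradients taken outside any given null set [20, Theorem 2.5.1]. So the first identity extends to $\mathbf V_i(\iota(\zeta))=\langle U(\zeta),\eta\rangle$ for every interior $\zeta$ and every $\eta\in\partial G_i(\zeta)$. ∎

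To handle the normal spaces we use $g_i(x)=\min(1,\operatorname{dist}(x,M_i))$. For $x\in M_i$ we have $g_i(x+y)=|\operatorname{proj}_{\mathcal N_x}y|+o(|y|)$. Therefore
$$\partial g_i(x)\text{ contains the unit ball of }\mathcal N_x.\tag{6}$$

### 3.3 Limits of tame functions

Limits in the index $m$ are taken along a fixed free ultrafilter, so every bounded sequence converges. Statements about $m$ need only hold on a set belonging to the ultrafilter.

**Proposition 7.** Let $(f_m,D^m)$ be $L_m$-tame pairs whose functions and partitions lie in one definable family. No bound on $L_m$ is assumed. Let $\mathcal H$ be a nonempty set. For each $h\in\mathcal H$, let $z_m(h)\in\operatorname{graph}f_m$ be a bounded sequence, with limit $z(h)$.

There are $h_0\in\mathcal H$ and a linear subspace $E\subset\mathbb R^n\times\mathbb R$ with the following properties, where $\bar z=z(h_0)=(\bar x,\bar e)$.

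**(a)** $\operatorname{dist}(z(h)-\bar z,E)=O(|z(h)-\bar z|^2)$, uniformly for $z(h)$ near $\bar z$.

**(b)** For each $(u,a)\in E$ there are a constant $\Lambda$, numbers $\epsilon_m\to0$, and $\Lambda$-Lipschitz fields $V_m$ on $\mathbb R^n$ such that $V_m(\bar x)\to u$ and
$$|\langle V_m(y),v\rangle-a|\le\Lambda|(y,f_m(y))-\bar z|+\epsilon_m\qquad(y\in\mathbb R^n,\ v\in D^m(y)).$$

*Proof.* On $\Omega=\mathbb R^n\times\mathbb R$, define
$$G_0^m(x,s)=\frac{f_m(x)-s}{\max(L_m,1)},\qquad G_i^m(x,s)=g_i^m(x).$$
The maps $\iota_m$ are uniformly Lipschitz. The sets $X_m=X(G^m)$ lie in one definable family, which we stratify uniformly.

Let $j$ be the least index such that $\operatorname{dist}(\iota_m(z_m(h)),X_m^j)\to0$ for every $h$. Choose $q_m(h)\in X_m^j$ with $|q_m(h)-\iota_m(z_m(h))|\to0$, and let $q(h)=\lim q_m(h)$.

By minimality of $j$, there are $h_0$ and $R>0$ such that $q_m:=q_m(h_0)$ is at distance at least $R$ from $X_m^{j-1}$. Let $\mathcal T_m$ be the tangent space at $q_m$. Put $\mathcal T=\lim\mathcal T_m$, $q=q(h_0)$ and $E=\pi(\mathcal T)$.

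*(a)* By (5), there are $r_0\in(0,R)$ and $C$, independent of $m$, such that on the manifold $Y_m=X_m^j\cap B(q_m,r_0)$,
$$\|P_y-P_{q_m}\|\le C|y-q_m|\le\tfrac12.$$
So $P_{q_m}:Y_m\to\mathcal T_m$ is a local diffeomorphism that shrinks tangent vectors by at most a factor $2$. The fibre $F_m=Y_m\cap(q_m+\mathcal T_m^\perp)$ is discrete, so by uniform finiteness its cardinality is bounded independently of $m$. Thus $F=\lim F_m$ is finite. Choose $r_1<r_0/3$ such that $q$ is the only point of $F$ within distance $3r_1$ of $q$.

Take $y\in Y_m$ with $r=|y-q_m|<r_1$. Starting at $y$, lift to $Y_m$ the segment from $P_{q_m}y$ to $P_{q_m}q_m$. The lift has length at most $2r$. It therefore stays in the compact set $X_m^j\cap\overline B(q_m,3r)\subset Y_m$ and exists along the whole segment. It ends at a point $y'\in F_m$ with
$$|y'-q_m|\le3r,\qquad |(I-P_{q_m})(y-y')|\le6Cr^2.$$

Apply this to $y=q_m(h)$ when $|q(h)-q|<r_1$. The endpoints $y'$ must tend to $q$, so
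$$\operatorname{dist}(q(h)-q,\mathcal T)\le6C|q(h)-q|^2.$$
Since $\pi q(h)=z(h)$ and $|q(h)-q|=O(|z(h)-\bar z|)$, this proves (a).

*(b)* Write $(u,a)=\pi\eta$ with $\eta\in\mathcal T$. The field $z\mapsto(1-|z-q_m|/R)_+\,\eta$ vanishes on $X_m^{j-1}$. Lemma 5 turns it into uniformly Lipschitz fields $\mathbf V_m$, tangent on $X_m$, with $\mathbf V_m(q_m)=P_{q_m}\eta\to\eta$.

Freeze the last variable of $\Omega$ at $\bar e$, and write
$$\pi\mathbf V_m(\iota_m(y,\bar e))=(V_m(y),a_m(y)).$$
These maps are uniformly Lipschitz, and $(V_m(\bar x),a_m(\bar x))\to(u,a)$. In the inequality of Lemma 6 the factor $\max(L_m,1)$ cancels, leaving
$$|\langle V_m(y),v\rangle-a_m(y)|\le C|f_m(y)-\bar e|\qquad(v\in\partial f_m(y)).$$
Lemma 6 and (6) also give $V_m(y)\perp\mathcal N_y$, so the same bound holds for $v\in D^m(y)$. Finally, $|a_m(y)-a|\le C|y-\bar x|+|a_m(\bar x)-a|$. ∎

### 3.4 A Łojasiewicz inequality with a Lipschitz witness

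**Proposition 8.** Let $(f,D)$ be $L$-tame and let $B$ be a closed ball centred at $0$. There are $\mu\in(0,1/2)$ and $K\ge1$ such that, for every sufficiently small $h>0$, some field $W:B\to\mathbb R^n$ satisfies
$$|W|\le Kh^{\mu-1},\qquad \operatorname{Lip}W\le K/h,$$
$$\langle W(x),v\rangle\ge\tfrac12\quad\text{whenever }x\in B,\ |f(x)-h|\le h/K,\ v\in D(x).$$

*Proof.* On the cone $\Omega=\{(hx,h):x\in2B,\ 0\le h\le1\}$, set
$$G_0(hx,h)=h(f(x)-h),\qquad G_i(hx,h)=h\,g_i(x).$$
At interior points, the Clarke subgradients of these functions are
$$\big(v,\ f(x)-\langle x,v\rangle-2h\big),\ v\in\partial f(x),\qquad\text{and}\qquad\big(\eta,\ g_i(x)-\langle x,\eta\rangle\big),\ \eta\in\partial g_i(x).\tag{7}$$
They are bounded, so $G$ is Lipschitz, and $|\iota(hx,h)|\le C_0h$ for some $C_0$. Stratify $X=X(G)$.

We claim that $|(I-P_z)z|/|z|\to0$ as $z\to0$ in $X$. Otherwise, curve selection gives a $C^1$ definable curve $z(t)\to0$ in one stratum along which this ratio is bounded below. That is impossible, because $z/|z|$ and the unit tangent $z'/|z'|$ have the same limit. Polynomial boundedness now gives $\mu\in(0,1/2)$ with
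$$|(I-P_z)z|=O(|z|^{1+\mu}).$$

Fix a small $h$. Apply Lemma 5, with $j=0$, to the $3$-Lipschitz field
$$z\longmapsto\min\big(1,(2-|z|/(C_0h))_+\big)\,z.$$
We obtain an $O(1)$-Lipschitz field $\mathbf V$, tangent on $X$, with $\mathbf V(z)=z+O(h^{1+\mu})$ for $|z|\le C_0h$.

For $x\in B$, write $\pi\mathbf V(\iota(hx,h))=(\Xi(x),a(x))$. Both components are $O(h)$-Lipschitz in $x$, and
$$\Xi(x)=hx+O(h^{1+\mu}),\qquad a(x)=h+O(h^{1+\mu}).$$
Hence $W(x)=(\Xi(x)-a(x)x)/h^2$ has the required size and Lipschitz constant.

By Lemma 6, (6) and (7), we have $W(x)\perp\mathcal N_x$ and
$$\big|h^2\langle W(x),v\rangle-a(x)(2h-f(x))\big|\le Ch|f(x)-h|\qquad(v\in D(x)).$$
Thus $\langle W(x),v\rangle=1+O(h^\mu)+O(|f(x)-h|/h)$. Taking $K$ large completes the proof. ∎

## 4. Proof of the descent inequality

The following lemma adapts Young's dyadic estimate [17]. The changes in $f$ telescope, so only a one-sided bound on them is needed.

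**Lemma 9.** Let $x,w$ be Lipschitz on an interval $I=[s,t]$ of length $\ell>0$, and let $v=\dot w-\dot x$. Suppose that $e(s)-e(t)\le A$, and that for all $r<r'$ in $I$,
$$\max\Big\{\Phi(r,r'),\ \frac{|w(r')-w(r)|^2}{r'-r}\Big\}\le A\Big(\frac{r'-r}{\ell}\Big)^\nu.$$
Then
$$\operatorname{diam}x(I)\le3\sqrt{A\ell},\qquad \Big|\int_Iv\Big|\le3\sqrt{A\ell}.$$
Moreover, with $C_\nu=6/(2^\nu-1)$, every $\Lambda$-Lipschitz field $V$ satisfies
$$\Big|\int_I\langle V(x(r))-V(x(t)),v(r)\rangle\,dr\Big|\le C_\nu\Lambda A\ell.$$

*Proof.* For $r<r'$ we have $e(r)\le e(s)+A$ and $e(r')\ge e(t)-A$. So $e(r)-e(r')\le3A$, and hence $|x(r')-x(r)|^2\le8A\ell$.

Divide $I$ into $2^j$ equal parts and sum the hypothesis over them. The increments satisfy
$$\sum|\Delta x|^2\le2\ell\,2^{-j}\big(A+2^{j}A\,2^{-j\nu}\big)\le4A\ell\,2^{-j\nu},\qquad \sum|\Delta w|^2\le A\ell\,2^{-j\nu}.$$
Therefore $\sum|\Delta(w-x)|^2\le9A\ell\,2^{-j\nu}$. The case $j=0$ bounds $\int_Iv$.

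Let $S_j$ be the right-endpoint Riemann sum of $\int_I\langle V(x),d(w-x)\rangle$ for this partition. By Cauchy–Schwarz, $|S_j-S_{j-1}|\le6\Lambda A\ell\,2^{-j\nu}$. The sums converge to the integral, and $S_0=\langle V(x(t)),\int_Iv\rangle$. Summing over $j\ge1$ gives the last claim. ∎

**Proof of Theorem 1.** Suppose that no constant works for some definable family. Then there is a sequence of instances, indexed by $m$, with
$$\sup_{s<t}\frac{\Phi(s,t)}{L^2\alpha^{1-\nu}(t-s)^\nu}\longrightarrow\infty.$$
We omit the index $m$ where possible. In each instance $\Phi(s,t)=O(t-s)$, so the supremum is attained on some interval $[s_0,s_0+\theta]$.

*Step 1: rescaling.* For $\lambda>0$, replace $x$ and $f$ by
$$t\mapsto\frac{x(s_0+\theta t)-x(s_0)}\lambda,\qquad y\mapsto\frac{\theta}{\lambda^2}\big(f(x(s_0)+\lambda y)-f(x(s_0))\big).$$
Rescale $w$, $D$ and the partition accordingly, and replace $(L,\alpha)$ by $(\theta L/\lambda,\alpha/\theta)$. This preserves (2) and the ratio above. The rescaled functions and partitions still lie in one definable family.

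The extremal interval is now $[0,1]$, with $x(0)=0$ and $e(0)=0$. Put $M=\Phi(0,1)>0$ and $p=x(1)$. Choose $\lambda$ so that $M+|p|^2=1$. By extremality,
$$\Phi(s,t)\le(t-s)^\nu\qquad(0\le s<t\le1).\tag{8}$$

Let $\beta^2=L^2\alpha^{1-\nu}$. Since $M/\beta^2\to\infty$ and $M\le1$, we have $\beta\to0$. Also $|p|\le L+\beta$, so
$$M\le L|p|+|p|^2/2\le3(L^2+\beta^2).$$
Thus $L^2/\beta^2=\alpha^{\nu-1}\to\infty$, which means $\alpha\to0$. We conclude that
$$\beta\to0,\qquad L\alpha=\beta\alpha^{(1+\nu)/2}\to0,\qquad L^2\alpha=\beta^2\alpha^\nu\to0.\tag{9}$$

*Step 2: record times.* Define
$$\psi(t)=e(t)+\langle p,x(t)\rangle-\big(\tfrac14|p|^2+\tfrac18\big)t.$$
Then $\psi(0)=0$ and $\psi(1)=M+\frac14|p|^2-\frac18\ge\frac18$. For $0<h<1/8$, let $\tau_m(h)$ be the first time at which $\psi=h$.

Let $t=\tau_m(h)$, $s<t$ and $d=|x(t)-x(s)|$. Since $\psi(s)\le\psi(t)$ and $|p|\le1$, we have $e(s)-e(t)\le d$. Then (8) gives $d^2\le2(t-s)(d+(t-s)^\nu)$. It follows that
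$$|x(t)-x(s)|\le4(t-s)^{(1+\nu)/2},\qquad |e(t)-e(s)|\le4(t-s)^\nu\qquad(0\le s\le t=\tau_m(h)).\tag{10}$$

The limit $\tau(h)=\lim\tau_m(h)$ is nondecreasing, so its set $\mathcal H$ of continuity points is dense in $(0,1/8)$. By (10) with $s=0$, the points $z_m(h)=(x,e)(\tau_m(h))$ are bounded. Apply Proposition 7 to them, obtaining $h_0\in\mathcal H$ and $E$.

For $h<h_0$ in $\mathcal H$, put
$$\ell=\tau(h_0)-\tau(h),\qquad \Delta z=(\Delta x,\Delta e)=z(h_0)-z(h),\qquad \bar p=\lim p.$$
Passing to the limit in (10) and in the definition of $\psi$ gives $|\Delta x|\le4\ell^{(1+\nu)/2}$, $|\Delta e|\le4\ell^\nu$, and
$$0<h_0-h=\Delta e+\langle\bar p,\Delta x\rangle-\big(\tfrac14|\bar p|^2+\tfrac18\big)\ell.\tag{11}$$
In particular $\ell>0$. Since $\tau$ is continuous at $h_0$, we have $\ell\to0$ as $h\uparrow h_0$. The implied constants below do not depend on $h$.

*Step 3: testing the equation.* Fix $(u,a)\in E$ and take the fields $V_m$ of Proposition 7(b). Let $I_m=[\tau_m(h),\tau_m(h_0)]$, of length $\ell_m$.

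If $|y-x(r)|\le L\alpha$ and $v'\in D(y)$, then
$$|\langle V_m(x(r))-V_m(y),v'\rangle|\le\Lambda L^2\alpha,\qquad |(y,f(y))-(x(r),e(r))|\le L\alpha+L^2\alpha.$$
Both bounds tend to zero by (9). Use Proposition 7(b) and (10), and take closed convex hulls. Uniformly for almost every $r\in I_m$, we get
$$|\langle V_m(x(r)),v(r)\rangle-a|\le8\Lambda\ell_m^\nu+o(1)\qquad(m\to\infty).$$

By (8), (9) and (10), Lemma 9 applies on $I_m$ with $A=4\ell_m^\nu$. Therefore
$$\Big\langle V_m\big(x(\tau_m(h_0))\big),\int_{I_m}v\Big\rangle=a\ell_m+O(\ell_m^{1+\nu})+o(1).$$
Since $\beta\to0$, we have $\int_{I_m}v\to-\Delta x$. In the limit,
$$\langle u,\Delta x\rangle+a\ell=O(\ell^{1+\nu})\qquad\text{for each }(u,a)\in E.\tag{12}$$

*Step 4: the contradiction.* Let $h\uparrow h_0$ in $\mathcal H$. By (12), $(0,1)\notin E$. Hence
$$E=\{(u,\langle g,u\rangle):u\in E_0\}$$
for some subspace $E_0\subset\mathbb R^n$ and some $g\in E_0$.

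Proposition 7(a) gives $|\Delta e|\le|g||\Delta x|+O(|\Delta z|^2)$. Since $\Delta z\to0$, this implies $|\Delta z|=O(|\Delta x|)$, and so $|\Delta z|^2=O(\ell^{1+\nu})$. Using Proposition 7(a) again,
$$\operatorname{dist}(\Delta x,E_0)=O(\ell^{1+\nu}),\qquad \Delta e=\langle g,\Delta x\rangle+O(\ell^{1+\nu}).$$
Applying (12) to a basis of $E$ now yields
$$\Delta x=-\ell g+O(\ell^{1+\nu}),\qquad \Delta e=-\ell|g|^2+O(\ell^{1+\nu}).$$
The right side of (11) therefore equals
$$-\big(|g+\tfrac12\bar p|^2+\tfrac18\big)\ell+O(\ell^{1+\nu}).$$
This is negative for small $\ell$, a contradiction. ∎

## 5. Noise, and proof of Theorem 2

Put $t_k=\sum_{i<k}\alpha_i$. Define $x$ and $w$ by linear interpolation of
$$x(t_k)=x_k,\qquad w(t_k)=-\sum_{i<k}\alpha_i\xi_i.$$
Then $v(t)=v_k$ on $(t_k,t_{k+1})$.

Consider a block of $N$ consecutive indices with steps at most $\bar\alpha$. Let $Z$ be the maximum of $|\sum\alpha_i\xi_i|/(\sum\alpha_i^2)^{1/2}$ over its subintervals. There are at most $N^2$ of these. The Burkholder and Minkowski inequalities, with (3), give
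$$\|Z\|_{L^q}\le C_q\,\sigma N^{2/q}\qquad(q\ge2).\tag{13}$$

We have $|\xi_i|\le Z$ on the block, and $\sum\alpha_i^2\le\bar\alpha^{1-\nu}(\sum\alpha_i)^{1+\nu}$ on each subinterval. Split a time interval into whole steps and at most two partial steps. This gives, for times in the block,
$$|w(t)-w(s)|\le3Z\bar\alpha^{(1-\nu)/2}|t-s|^{(1+\nu)/2},\qquad |x(t)-x_k|\le(L+Z)\bar\alpha\ \text{ on }[t_k,t_{k+1}].\tag{14}$$
So (2) holds on the block with parameters $L+3Z$ and $\bar\alpha$. The constant of Theorem 1 does not depend on $L$, so we may apply that theorem to each sample path.

**Proof of Theorem 2.** Split the run into $J$ blocks of $N$ steps. Each lasts a time $\ell=\delta/\epsilon$. Take $C\ge1$ from Theorem 1, and for block $j$ put
$$H_j=C(L+3Z_j)^2\alpha N^\nu,\qquad A_j=f(x_{(j-1)N+1})-f(x_{jN+1})+2H_j.$$
By Theorem 1, $A_j\ge H_j$, and Lemma 9 applies to the block with $A=A_j$.

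Suppose that $A_j\le\delta\epsilon/9$. Then the block has diameter at most $\delta$, and the mean of its $v_k$ has norm at most $\epsilon$. Every iterate in the block is then $(\delta,\epsilon)$-stationary.

By (13) with $q=4/\nu$, we have $\mathbb EH_j\le C'L^2\alpha N^{2\nu}$. Telescoping gives
$$\frac1J\sum_j\mathbb EA_j\le\frac\Delta J+2C'L^2\alpha N^{2\nu}.$$
Markov's inequality and $\alpha=\delta/(\epsilon N)$ finish the proof. ∎

## 6. Proof of Theorem 3

We may assume $\gamma<1$, since in (a) we can decrease $\gamma$. Let $Z_m$ correspond to the block $2^m\le k<2^{m+1}$. By (13) and the Borel–Cantelli lemma, almost surely $Z_m=O(2^{m\nu})$ for every $\nu>0$.

Fix a bounded run with this property. Let $B$ be a closed ball centred at $0$ that contains the unit neighbourhood of the interpolated path. The argument uses $f$ and $D$ only on $B$, so we may assume that $(f,D)$ is $L$-tame.

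*Step 1: approximate descent.* Fix $0<b<\gamma/(1-\gamma)$. Choose $\nu>0$ so small that
$$\nu<\frac{\gamma(1-\nu)}2,\qquad \frac{\gamma-3\nu}{1-\gamma}>b+\nu.$$
Sum the Hölder constants in (14) over the dyadic blocks. This shows that (2) holds on $[t_k,\infty)$ with $\alpha=k^{-\gamma}$ and with $L$ replaced by $O(k^\nu)$. The resulting factor in Theorem 1 is $O(k^{3\nu-\gamma})$.

Since $t_{k+1}=O(k^{1-\gamma})$, for all large $S$ and all $t>s\ge S$ we obtain
$$\max\Big\{\Phi(s,t),\ \frac{|w(t)-w(s)|^2}{t-s}\Big\}\le S^{-b}\Big(\frac{t-s}S\Big)^\nu.\tag{15}$$
Likewise, $|x(t)-x_k|\le S^{-b}$ whenever $t\ge S$ and $t\in[t_k,t_{k+1}]$.

Summing (15) over dyadic time intervals gives $e(t)\le e(s)+O(s^{-b})$ for all $t\ge s$. As $e$ is bounded, it converges. Subtract a constant from $f$ so that the limit is $0$. Then
$$e(s)\ge-O(s^{-b}).\tag{16}$$

*Step 2: decay of the values.* Take $\mu$ and $K$ from Proposition 8, and put $b'=\min(b,1+\mu)$. We prove that
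$$|e(t)|=O(t^{-b'}).\tag{17}$$
Choose $c>0$ with $Kc(1+L+C_\nu)\le1/6$. Then choose an integer $J$ with $(1-c/2)^J\le2^{-b'}$.

**Claim.** Let $S$ be large, $\ell=S/J$, and $I=[s,s+\ell]\subset[S,2S]$. If $h:=e(s)\ge(2/c)S^{-b'}$, then $e(s+\ell)\le(1-c/2)h$.

Suppose not. Since $S^{-b}\le ch/2$, inequality (15) gives $|e-h|\le ch$ throughout $I$. Moreover, Lemma 9 applies on $I$ with $A=ch$.

For large $S$ the number $h$ is small, so Proposition 8 provides a field $W$. For $r\in I\cap(t_k,t_{k+1})$, we have $|f(x_k)-h|\le(1+L)ch\le h/K$. Hence
$$\langle W(x(r)),v(r)\rangle\ge\tfrac12-(K/h)\,S^{-b}L\ge\tfrac13.$$
Integrating and using Lemma 9,
$$\frac\ell3\le3Kh^{\mu-1}\sqrt{ch\ell}+C_\nu Kc\,\ell\le3Kh^{\mu-1}\sqrt{ch\ell}+\frac\ell6.$$
Thus $\ell=O(h^{2\mu-1})=O(S^{b'(1-2\mu)})$. This is $o(S)$, because $(1+\mu)(1-2\mu)<1$. That contradicts $\ell=S/J$ and proves the claim.

Divide $[S,2S]$ into $J$ equal intervals. If the claim applies to all of them, then $e(2S)\le2^{-b'}e(S)$. Otherwise $e(s)<(2/c)S^{-b'}$ for some $s\in[S,2S]$, and (15) gives $e(2S)\le(1+2/c)S^{-b'}$. By induction, $t^{b'}e(t)$ is bounded above. Together with (16), this proves (17).

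*Step 3: convergence.* If $\gamma>1/2$, choose $b>1$, so that $b'>1$. By (15) and (17),
$$\operatorname{diam}x([S,2S])=O\big(S^{(1-b')/2}\big).$$
These bounds are summable over $S=2^j$. Hence $x(t)$ converges to some $x_*$.

*Step 4: stationarity.* For $t\ge S$, put $A(t)=e(t)-e(t+1)+2S^{-b}$. By (15), $A(t)\ge S^{-b}$, and Lemma 9 applies on $[t,t+1]$ with this value of $A$.

Let $t\in[t_k,t_{k+1})$. The subgradients used during $[t,t+1]$ are evaluated within distance $3\sqrt{A(t)}+2S^{-b}\le5\sqrt{A(t)}$ of $x_k$. Their time average has norm at most $3\sqrt{A(t)}$. So
$$\rho(x_k)^2\le25A(t).\tag{18}$$
Taking $t=S=t_k$ and using (17) gives $\rho(x_k)^2=O(t_k^{-b'})$. In particular $\rho(x_*)=0$, which completes (a).

Now suppose that $\alpha_k\asymp k^{-\gamma}$, and let $S=t_N\asymp N^{1-\gamma}$. Integrate (18) over $[t_N,t_{2N}]$. The values of $e$ telescope, and (17) gives
$$\sum_{N\le k<2N}\alpha_k\rho(x_k)^2=O(S^{-b'}+S^{1-b}).$$
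Dividing by $N\alpha_N\asymp S$ bounds the mean square by $O(S^{-2}+S^{-b})$. We also have $\rho(x_N)^2=O(S^{-b'})=O(S^{-1}+S^{-b})$. Taking $b$ close to $\gamma/(1-\gamma)$ proves (b). ∎

## 7. Proof of Proposition 4

**(a)** Identify $\mathbb R^4$ with $\mathbb C^2$, let $\omega=e^{2\pi i/3}$, and define
$$f(u,y)=\frac{\max_{j\in\{0,1,2\}}\operatorname{Re}(\omega^{-j}u\bar y)}{\max(|y|,1/2)}.$$
This function is locally Lipschitz and semialgebraic. Write $y=|y|e^{i\theta}$ and $\zeta=\omega^{-j}e^{-i\theta}u$. Where $|y|>1/2$, $\zeta\ne0$ and $|\arg\zeta|<\pi/3$, the function is smooth and equals $\operatorname{Re}\zeta$. There,
$$\nabla_uf=\omega^je^{i\theta},\qquad \nabla_yf=iy\,\operatorname{Im}\zeta/|y|^2.\tag{19}$$

Let $\alpha_k=ck^{-1/2}$ for $k\ge k_0$. Let $\mathcal B$ be the set of sequences $(b_k)_{k\ge k_0}$ with values in $[0.1,0.4]$. It is convex, and compact in the product topology. Given $b\in\mathcal B$, define
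$$y_{k_0}=1,\qquad y_{k+1}=y_k\big(1-i\alpha_k^2b_k/|y_k|^2\big).$$
Since $\sum\alpha_k^4<\infty$, the moduli $|y_k|$ increase to a finite limit. The arguments $\theta_k$ satisfy
$$\theta_k-\theta_{k+1}=\arctan\big(\alpha_k^2b_k/|y_k|^2\big).$$
This quantity is at most $\alpha_k^2$ and is of order $1/k$. So $(y_k)$ accumulates on a whole circle.

Summation by parts and Dirichlet's test give
$$s_k:=\sum_{j\ge k}\alpha_j\omega^j=\omega^k\alpha_k\Big(\frac1{1-\omega}+O(1/k)\Big).$$
Define
$$u_k=\sum_{j\ge k}\alpha_j\omega^je^{i\theta_j}=s_ke^{i\theta_k}+\sum_{j>k}s_j\big(e^{i\theta_j}-e^{i\theta_{j-1}}\big).$$
The last series converges uniformly in $b$, and its sum is $O(\sum_{j\ge k}\alpha_j^3)=O(c^2\alpha_k)$. Hence, with an absolute implied constant,
$$\zeta_k:=\omega^{-k}e^{-i\theta_k}u_k=\alpha_k\Big(\frac{e^{i\pi/6}}{\sqrt3}+O(c^2+1/k_0)\Big).$$

Take $c$ small and $k_0$ large. Then $|\arg\zeta_k|<\pi/3$, and $b\mapsto(\operatorname{Im}\zeta_k/\alpha_k)_k$ is a continuous map from $\mathcal B$ to itself. By the Schauder–Tychonoff theorem it has a fixed point. For this $b$, formula (19) shows that $(u_k,y_k)$ is a gradient descent sequence. Since $u_k\to0$, this proves (a).

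**(b)** Let $\alpha_k=k^{-\gamma}$. First take $f(x)=x^2/2$, with $x_1=0$ and independent standard Gaussian noise. This classical iteration converges almost surely, and $\rho(x)=|x|/2$. The iterate $x_k$ is a centred Gaussian whose variance satisfies
$$\operatorname{Var}x_{k+1}=(1-\alpha_k)^2\operatorname{Var}x_k+\alpha_k^2.$$
By induction, $\operatorname{Var}x_k\ge\alpha_k/2$ for $k\ge2$. So $\mathbb E\min(1,k^\gamma x_k^2)$ is bounded below by a positive constant. By dominated convergence, the mean square in Theorem 3(b) cannot be $o(N^{-\gamma})$ almost surely.

Next take $f(x)=x^{2m}$ with $m\ge2$, no noise, and $x_1>0$ small. Then $x_k\downarrow0$ and $x_{k+1}^{2-2m}-x_k^{2-2m}\asymp\alpha_k$. Therefore
$$\rho(x_k)^2\asymp x_k^{4m-2}\asymp k^{-(2-2\gamma)(2m-1)/(2m-2)}.$$
Letting $m\to\infty$ excludes every exponent larger than $2-2\gamma$. ∎
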